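\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fc}{\mathfrak c}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\V}{\mathbb V}
\newcommand{\bW}{\mathbb W}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\hs}{hs}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}

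\begin{document}

\title[Cohomology of Hyper Current Algebras]{Cohomology of Hyper Current Algebras and the Strong Macdonald Theorem\\ in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simple, simply connected Chevalley group. We prove that the cohomology of the arc group $G[[t]]$, acting by conjugation on its own coordinate ring, is the algebra of differential forms on the arc space of $G/\!/G$. This holds over $\Z$ and hence over every commutative ring, except that $6$ must be inverted in type $G_2$. We deduce that the strong Macdonald theorem of Fishel, Grojnowski and Teleman holds in every very good characteristic. So do the theorems of Feigin--Frenkel and Frenkel--Teleman on the vacuum module at the critical level, in their associated graded form. The proof is algebraic and rests on the Weyl modules of hyper loop and hyper current algebras. For the latter we also obtain a Peter--Weyl theorem, BGG reciprocity, and all extension groups between Weyl modules and their duals.
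\end{abstract}

\maketitle

\section*{Introduction}

Let $\g$ be a complex simple Lie algebra and $G$ the corresponding simply connected Chevalley group. Garland's integral form \cite{Ga} attaches Hopf algebras over any field to $\g[t,t^{-1}]$ and $\g[t]$, called the hyper loop algebra and the hyper current algebra. Jakeli\'c and Moura \cite{JM} began the study of the finite-dimensional modules for the first of these. They classified the simple modules, constructed Weyl modules, and conjectured that these are reductions modulo $p$ of the Weyl modules of Chari and Pressley \cite{CP}. Assuming their conjecture, they found the blocks. Bianchi, Macedo and Moura \cite{BMM} then passed to the hyper current algebra and proved the predicted dimension formula, except in type $G_2$ for $p=2,3$. These results give the characters of the Weyl modules and say which simple modules are linked by extensions. They do not determine any higher cohomology.

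In characteristic zero, the central result on the cohomology of $\g[t]$ is the strong Macdonald theorem of Fishel, Grojnowski and Teleman \cite[Theorem B]{FGT}. Write $JX$ for the arc space of a scheme $X$ and $\cG=JG=G[[t]]$. The theorem states that
\[
H^\bullet(\cG,\C[J\g])\cong\Omega^\bullet_{J(\g/\!/G)}.
\]
It implies the conjecture of Hanlon \cite{Ha} and Feigin on the cohomology of $\g[t]/t^n$, and with it Macdonald's constant term identity. It also underlies the computation by Frenkel and Teleman \cite{FT} of the self-extensions of the vacuum module at the critical level. The proof in \cite{FGT} finds harmonic representatives by means of a Hermitian metric and a Nakano type identity. It therefore gives no information at any given prime.

Our main result, Theorem \ref{group}, is an integral theorem of this kind. It concerns the action of $\cG$ on itself by conjugation and states that
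\[
H^\bullet(\cG,R[\cG])\cong\Omega^\bullet_{J(G/\!/G)/R}
\]
for every commutative ring $R$. In type $G_2$ we have to assume that $6$ is invertible in $R$, a restriction which comes only from our use of \cite{BMM}. Localizing at the identity of $G$, we deduce in Theorem \ref{lie} that the strong Macdonald theorem holds over every field of very good characteristic. Over $\C$ this gives a proof with no harmonic theory. Theorem \ref{crit} then determines the cohomology of the critical vacuum module in very good characteristic. Its degree zero part is the polynomiality of the Feigin--Frenkel center \cite{FF}. As far as we know, that was previously available only for $p$ greater than the Coxeter number \cite{ATV,DL}.

The link with Weyl modules is as follows. The coordinate ring of $\cG$ has a filtration indexed by the dominant weights $\lambda$. Its layers are dual to $\bW(\lambda)\otimes_{A_\lambda}\bW(\lambda)$, where $\bW(\lambda)$ is the global Weyl module and $A_\lambda$ is the coordinate ring of the space of Drinfeld polynomials. Each layer contributes the dual of $\Omega^\bullet_{A_\lambda}$, which gives an upper bound for the cohomology. Explicit cocycles attain the bound.

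In characteristic zero this filtration is the Peter--Weyl theorem of Feigin, Khoroshkin and Makedonskyi \cite{FKM}, a form of the BGG reciprocity proved by Chari and Ion \cite{CI}. Theorem \ref{pw} carries it to positive characteristic, using analogues of Donkin's generalized Schur algebras \cite{Do}. Related integral structures appear in the cell theory of quantum loop algebras \cite{BN,Cu} and in Kato's work on semi-infinite flag manifolds \cite{Ka}. The homological formalism is that of heredity chains \cite{CPS,Kl}, whose good behavior in Hochschild homology is well known \cite{Ke}. The new point is that, for current algebras, this formalism computes the cohomology in the strong Macdonald theorem and does so in a characteristic-free way.

Section \ref{s1} fixes notation and relates the hyper current algebra to $\cG$. Section \ref{s2} recalls the Weyl modules and the two known theorems about them that we use. In Section \ref{s3} we prove the Peter--Weyl theorem and derive its homological consequences. The main theorems are in Section \ref{s4}.

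\section{Hyperalgebras and Arc Groups}\label{s1}

\subsection{Preliminaries}

Fix a Chevalley basis $\{x_\alpha^\pm,h_i\}$ of $\g$, where $\alpha$ runs over the positive roots and $i\in I=\{1,\dots,\ell\}$. Let $P\supset P^+$ be the weights and dominant weights, $\omega_i$ the fundamental weights, $\le$ the dominance order and $\cW$ the Weyl group. We regard $G$ and its maximal torus $T$ as group schemes over $\Z$. When a base ring is understood, $\g$ also denotes the Lie algebra of $G$ over that ring. Set $\A=\Z[1/6]$ in type $G_2$ and $\A=\Z$ otherwise. Throughout, $\F$ is a field which is an $\A$-algebra.

For an affine scheme $X$, the arc space is defined by $JX(R)=X(R[[t]])$. A function $f$ on $X$ gives functions $f_r$ on $JX$ by $f(x(t))=\sum_{r\ge0}f_r(x)t^r$. We grade the coordinate ring of $JX$ by $\deg f_r=r$. If $X\to Y$ is \'etale, then $JX=X\times_YJY$. Put $\cG=JG$ and $\cT=JT$, and let $\cT_1$ be the kernel of $\cT\to T$. Cohomology of $\cG$ means rational cohomology. It is computed by the standard complex $M\otimes\Z[\cG]^{\otimes\bullet}$ \cite[I.4]{Ja}.

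For a graded space $M=\bigoplus_{d\ge0}M^d$ with finite-dimensional components, $M^*$ is the graded dual and $\hs M=\sum_d(\dim M^d)q^d$. Inequalities of power series are coefficientwise. We write
\[
(q)_m=\prod_{r=1}^m(1-q^r),\qquad (q)_\lambda=\prod_{i\in I}(q)_{\lambda(h_i)},\qquad |\lambda|=\sum_{i\in I}\lambda(h_i).
\]

\subsection{Integral Forms}

Put $x^\pm_{\alpha,r}=x^\pm_\alpha\otimes t^r$ and define $\Lambda_{i,r}$ by
\[
\sum_{r\ge0}\Lambda_{i,r}u^r=\exp\Big(-\sum_{s\ge1}\frac{h_i\otimes t^s}{s}u^s\Big).
\]
Let $U_\Z\subset U(\g[t])$ be the subring generated by the divided powers $(x^\pm_{\alpha,r})^{(k)}$ with $r,k\ge0$. The hyper current algebra is $U=U_\Z\otimes\F$, graded by the degree in $t$. Its degree zero part is the hyperalgebra $U(\g)_\F$ of $G$. We use the following results of Garland \cite{Ga}; see also \cite[Section 1]{JM} and \cite{BMM}. Multiplication gives an isomorphism
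\begin{equation}\label{pbw}
U_\Z^-\otimes U(\h)_\Z\otimes\Z[\Lambda_{i,r}:i\in I,\ r\ge1]\otimes U^+_\Z\cong U_\Z.
\end{equation}
Here $U^\pm_\Z$ has a basis of ordered monomials in the $(x^\pm_{\alpha,r})^{(k)}$, and $U(\h)_\Z$ has a basis of products $\prod_i\binom{h_i}{k_i}$. Modulo the left ideal generated by the augmentation ideal of $U_\Z^+$, we have
\begin{equation}\label{garland}
(x^+_{\alpha_i,0})^{(r)}(x^-_{\alpha_i,1})^{(r)}\equiv(-1)^r\Lambda_{i,r}.
\end{equation}
Let $\tau$ be the Chevalley anti-involution of $U$. It preserves degrees, exchanges $U^+$ and $U^-$, and fixes the two middle factors in \eqref{pbw}.

\subsection{Three Lemmas}

Viewing $U_\Z\otimes\Q$ as distributions at the identity gives a graded Hopf pairing with $\Q[\cG]$.

\begin{lem}\label{pair}
The pairing takes integer values on $U_\Z\times\Z[\cG]$. No nonzero element of $\F[\cG]$ is orthogonal to $U$. Moreover, the pairing identifies $\F[\Lambda_{i,r}]$ with the graded dual algebra of the coalgebra $\F[\cT_1]$.
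\end{lem}

\begin{proof}
The scheme $\cG_\F$ is integral. Its functions therefore restrict injectively to the arc space of the big cell. The latter is the product of $T$, $\cT_1$ and the arc groups of the root subgroups, and by \eqref{pbw} we may treat these factors separately. For a root subgroup, the monomials in divided powers are dual to the monomials in the coordinates. For $T$, the algebra $U(\h)_\Z$ is the algebra of distributions, and these separate functions over every field.

The group $\cT_1$ is the product of $\ell$ copies of the group of series $b(t)=1+\sum_{r\ge1}b_rt^r$. Identify $\Z[b_1,b_2,\dots]$ with the ring of symmetric functions, with $b_r$ the complete symmetric function. Then $\log b(t)=\sum p_rt^r/r$. So $h_i\otimes t^r$ is the Hall scalar product with the power sum $p_r$, and $(-1)^r\Lambda_{i,r}$ is the scalar product with the $r$-th elementary symmetric function. The Hall product is a perfect Hopf pairing over $\Z$, which proves the remaining claims.
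\end{proof}

For $h\in\cT_1$, put $b_i(t)=\omega_i(h)$ and write $b_i'(t)/b_i(t)=\sum_{r\ge0}\theta_{i,r}(h)t^r$. Each $\theta_{i,r}$ is a homomorphism from $\cT_1$ to the additive group.

\begin{lem}\label{torus}
$H^\bullet(\cT_1,\F)$ is the exterior algebra on the classes $\theta_{i,r}$, $i\in I$, $r\ge0$.
\end{lem}

\begin{proof}
By Lemma \ref{pair}, the standard complex is the graded dual of the bar complex of the polynomial ring $\F[\Lambda_{i,r}]$. Hence the cohomology is the exterior algebra on $H^1$, and $H^1$ has dimension $\ell$ in each positive degree. The polynomial $\theta_{i,r}$ has degree $r+1$, involves only the coefficients of $b_i$, and contains the term $(-1)^rb_{i,1}^{r+1}$. So $\theta_{1,r},\dots,\theta_{\ell,r}$ are linearly independent over $\F$. Since the action on $\F$ is trivial, there are no nonzero $1$-coboundaries.
\end{proof}

For $h\in\cG$, let $h'h^{-1}\in J\g$ be its logarithmic derivative with respect to $t$. If $X$ is an affine $G$-scheme, then $\cG$ acts on functions on $JX$ by $(hf)(x)=f(h^{-1}x)$. The following construction is used in \cite{FGT} for $X=\g$.

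\begin{lem}\label{cocycle}
Let $\mu:X\to\g^*$ be $G$-equivariant. The coefficient of $t^r$ in
\[
c_\mu(h)(x)=\langle\mu(x),h'h^{-1}\rangle,\qquad h\in\cG,\ x\in JX,
\]
is a $1$-cocycle of degree $r+1$ with values in the functions on $JX$.
\end{lem}

\begin{proof}
We have $(h_1h_2)'(h_1h_2)^{-1}=h_1'h_1^{-1}+{\rm Ad}(h_1)(h_2'h_2^{-1})$. By equivariance, $c_\mu(h_1h_2)(x)=c_\mu(h_1)(x)+c_\mu(h_2)(h_1^{-1}x)$.
\end{proof}

\section{Review of Weyl Modules}\label{s2}

\subsection{Global and Local Weyl Modules}

Let $\mathcal C$ be the category of $U$-modules which are direct sums of finitely many weight spaces for $U(\h)_\F$, with weights in $P$. It contains all finite-dimensional modules. By \eqref{pbw}, each object is a union of finite-dimensional $U(\g)_\F$-modules, so its set of weights is $\cW$-invariant.

Call a finite set $\Pi\subset P^+$ saturated if it contains every dominant weight lying below one of its elements. Let $S_\Pi$ be the quotient of $U$ by the two-sided ideal generated by the kernel of the evaluation map $U(\h)_\F\to\F^{\cW\Pi}$. This is a graded algebra which inherits $\tau$. It contains the weight idempotents $e_\mu$, $\mu\in\cW\Pi$, and its modules are the objects of $\mathcal C$ with weights in $\cW\Pi$. Put
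\[
A_\lambda=\F[\Lambda_{i,r}:i\in I,\ 1\le r\le\lambda(h_i)],\qquad \hs A_\lambda=1/(q)_\lambda.
\]

\begin{lem}\label{basic}
Let $\lambda$ be maximal in $\Pi$, and put $S=S_\Pi$ and $e=e_\lambda$.
\begin{enumerate}
\item The kernel of $S\to S_{\Pi\setminus\{\lambda\}}$ is $SeS$.
\item The $U$-module $Se$ depends only on $\lambda$, and its weights are $\le\lambda$.
\item The homomorphism $A_\lambda\to eSe$, $a\mapsto ae$, is surjective.
\end{enumerate}
\end{lem}

\begin{proof}
A module killed by $e$ has no weight in $\cW\lambda$, which gives (a). No element of $\cW\Pi$ is greater than $\lambda$. Hence the augmentation ideal of $U^+$ kills $e$, and the weights of $Se$ are $\le\lambda$ by \eqref{pbw}. Now $Se$ is the universal $S$-module generated by a vector of weight $\lambda$. It is therefore unchanged when $\Pi$ is replaced by $\{\mu\in P^+:\mu\le\lambda\}$, which proves (b).

By \eqref{pbw} again, $eSe=\F[\Lambda_{i,r}]e$. If $r>\lambda(h_i)$, then $\lambda-r\alpha_i$ is conjugate to a weight greater than $\lambda$. Thus $(x^-_{\alpha_i,1})^{(r)}e=0$, and \eqref{garland} gives $\Lambda_{i,r}e=0$.
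\end{proof}

\begin{defn}
The global Weyl module is the $(U,A_\lambda)$-bimodule $\bW(\lambda)=Se$. For a homomorphism $a:A_\lambda\to\F$, the local Weyl module is $W(\lambda,a)=\bW(\lambda)\otimes_{A_\lambda}\F_a$. When $a$ is the augmentation we obtain a graded module, denoted by $W(\lambda)$.
\end{defn}

The homomorphism $a$ is recorded by the Drinfeld polynomials $\sum_{r\le\lambda(h_i)}a(\Lambda_{i,r})u^r$.

\subsection{Characters}

Let $W^0(\lambda)$ be the module $W(\lambda)$ for $\F=\Q$ and put $w_\lambda(q)=\hs W^0(\lambda)$. This is a polynomial \cite{CP}. Let $V^0(\mu)$ be the simple $\g_\Q$-module of highest weight $\mu$, and let $[\ :\ ]_q$ denote graded composition multiplicity.

\begin{thm}[{\cite[Section 1.5]{BMM}}]\label{bmm}
Consider the $U$-module generated by a vector $v$ of weight $\lambda$ subject to
\[
(x^+_{\alpha,r})^{(k)}v=\Lambda_{i,k}v=(x^-_{\alpha,0})^{(l)}v=0\qquad(r\ge0,\ k\ge1,\ l>\lambda(h_\alpha)).
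\]
Its dimension is $\dim W^0(\lambda)$.\hfill\qedsymbol
\end{thm}

This is stated in \cite{BMM} for algebraically closed fields, and the general case follows by extension of scalars. It is the only point where the restriction in type $G_2$ is used.

\begin{cor}\label{hsW}
$\hs W(\lambda)=w_\lambda(q)$.
\end{cor}

\begin{proof}
The generator of $W(\lambda)$ satisfies the relations of Theorem \ref{bmm}, so $\dim W(\lambda)\le w_\lambda(1)$. If $v$ generates $W^0(\lambda)$, then $U_\Z v=U^-_\Z v$ is a graded lattice in $W^0(\lambda)$. Its reduction to $\F$ is a graded quotient of $W(\lambda)$ with Hilbert series $w_\lambda(q)$.
\end{proof}

\begin{thm}[\cite{CI}]\label{ci}
In characteristic zero, $P^0(\mu)=U(\g[t])\otimes_{U(\g)}V^0(\mu)$ is filtered by global Weyl modules with graded multiplicities $[W^0(\lambda):V^0(\mu)]_q$, and
\[
\hs P^0(\mu)=\sum_{\lambda\in P^+}[W^0(\lambda):V^0(\mu)]_q\,\frac{w_\lambda(q)}{(q)_\lambda}.
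\]
\end{thm}

We use only the displayed identity. Its proof in \cite{CI} goes through specialized Macdonald polynomials and does not depend on \cite{FGT}.

\section{The Category $\mathcal C$}\label{s3}

\subsection{The Peter--Weyl Theorem}

Let $C_\Pi\subset\F[\cG]$ be the orthogonal complement of the kernel of $U\to S_\Pi$. By Lemma \ref{pair}, it is a graded subcoalgebra which embeds in $S_\Pi^*$. It contains the matrix coefficients of every $\cG$-module with weights in $\cW\Pi$. In particular $\F[\cG]=\bigcup_\Pi C_\Pi$.

\begin{thm}\label{pw}
Let $\lambda$ be maximal in the saturated set $\Pi$, and put $S=S_\Pi$ and $e=e_\lambda$.
\begin{enumerate}
\item $C_\Pi=S^*$.
\item $eSe=A_\lambda$, and $Se$ and $eS$ are free $A_\lambda$-modules of finite rank.
\item Multiplication $Se\otimes_{A_\lambda}eS\to SeS$ is bijective.
\end{enumerate}
\end{thm}

\begin{proof}
Lift a homogeneous basis of $W(\lambda)$ to a subset $B\subset Se$ containing $e$. By the graded Nakayama lemma, $B$ generates $Se$ and $\tau(B)$ generates $eS$ over $A_\lambda$. We obtain surjections
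\begin{equation}\label{surj}
A_\lambda^{\oplus B\times B}\longrightarrow Se\otimes_{A_\lambda}eS\longrightarrow SeS.
\end{equation}
Corollary \ref{hsW}, Lemma \ref{basic}(a) and induction on $|\Pi|$ give
\begin{equation}\label{squeeze}
\hs C_\Pi\le\hs S_\Pi\le\sum_{\nu\in\Pi}\frac{w_\nu(q)^2}{(q)_\nu}.
\end{equation}
It suffices to prove that both inequalities are equalities. Then (a) holds and both maps in \eqref{surj} are bijective, which gives (c). Restricting to the summands indexed by $B\times\{e\}$ shows that $B$ is an $A_\lambda$-basis of $Se$, which gives (b).

First let $\F=\Q$; this case is in \cite{FKM}. Choose a chain of saturated sets $\emptyset=\Pi_0\subset\Pi_1\subset\cdots$ which passes through $\Pi$, exhausts $P^+$, and adds one weight at each step. If $\nu$ is added at step $m$, let $K_\nu$ be the kernel of $S_{\Pi_m}\to S_{\Pi_{m-1}}$. It is a quotient of $\bW(\nu)\otimes_{A_\nu}\bW(\nu)^\tau$, where the superscript denotes the right module obtained through $\tau$. Nakayama's lemma gives
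\begin{equation}\label{layer}
\hs\big(K_\nu\otimes_{U(\g)}V^0(\mu)\big)\le[W^0(\nu):V^0(\mu)]_q\,\frac{w_\nu(q)}{(q)_\nu}.
\end{equation}
For fixed $d$, the module $P^0(\mu)/P^0(\mu)^{>d}$ is finite-dimensional. Hence $P^0(\mu)\to S_{\Pi_m}\otimes_{U(\g)}V^0(\mu)$ is bijective in degrees $\le d$ for large $m$. By complete reducibility over $\g$, the left sides of \eqref{layer} therefore add up to $\hs P^0(\mu)$. Theorem \ref{ci} forces equality in \eqref{layer} for every $\nu$. Multiplying by $\dim V^0(\mu)$ and summing over $\mu$, we get $\hs K_\nu=w_\nu(q)^2/(q)_\nu$. So the second inequality in \eqref{squeeze} is an equality.

The finite-dimensional graded $\g[t]$-module $S/S^{>d}$ integrates to $\cG$, because $G$ is simply connected and $t\g[t]$ acts nilpotently. Every linear form on $S/S^{>d}$ is thus a matrix coefficient of $\cG$, and $C_\Pi=S^*$.

Now let $\F$ be arbitrary, and let $L$ be the intersection of $\Z[\cG]$ with the coalgebra $C_\Pi$ formed over $\Q$. This is a graded subcomodule of $\Z[\cG]$ with weights in $\cW\Pi$. As an abelian group it is a pure subgroup of the free group $\Z[\cG]$. Hence $L\otimes\F$ embeds in $\F[\cG]$, and its image lies in $C_\Pi$. By the previous case, its Hilbert series is the right side of \eqref{squeeze}.
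\end{proof}

\subsection{Extensions and Reciprocity}

\begin{prop}\label{epi}
If $\Pi\subset\Pi'$ are saturated, then $S_\Pi\otimes^{L}_{S_{\Pi'}}S_\Pi\cong S_\Pi$. Consequently $\Ext^\bullet_{\mathcal C}(M,N)=\Ext^\bullet_{S_\Pi}(M,N)$ for all $S_\Pi$-modules $M$ and $N$.
\end{prop}

\begin{proof}
We may assume that $\Pi'=\Pi\cup\{\lambda\}$. By Theorem \ref{pw}, the kernel $K$ of $S_{\Pi'}\to S_\Pi$ is, as a left module, a direct sum of copies of $S_{\Pi'}e_\lambda$. So $K$ is projective. Also $S_\Pi\otimes_{S_{\Pi'}}K=K/K^2=0$, and the first claim follows. It implies that $\Ext^\bullet_{S_{\Pi'}}(M,N)$ does not depend on $\Pi'$. The Yoneda groups in $\mathcal C$ are the direct limits of these groups.
\end{proof}

For a finite-dimensional module $M$, let $M^\vee$ be the dual space with $U$ acting through $\tau$. Let $V(\mu)$ be the simple $U(\g)_\F$-module of highest weight $\mu$, regarded as a graded $U$-module in degree zero.

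\begin{cor}\label{bgg}\hfill
\begin{enumerate}
\item The group $\Ext^n_{\mathcal C}(W(\lambda,a),W(\mu,b)^\vee)$ has dimension $\binom{|\lambda|}{n}$ if $(\lambda,a)=(\mu,b)$, and is zero otherwise.
\item For $\mu\in\Pi$, the graded projective cover of $V(\mu)$ over $S_\Pi$ has a finite filtration by shifts of the modules $\bW(\lambda)$, $\lambda\in\Pi$. The graded multiplicity of $\bW(\lambda)$ is $[W(\lambda):V(\mu)]_q$.
\end{enumerate}
\end{cor}

\begin{proof}
Since $\Ext^n(M,N^\vee)\cong\Ext^n(N,M^\vee)$, we may assume in (a) that $\lambda\not<\mu$. Choose $\Pi$ containing $\mu$ and having $\lambda$ as a maximal element. Tensoring the Koszul resolution of $\F_a$ with $\bW(\lambda)$ gives a projective resolution of $W(\lambda,a)$. The group in question is therefore $\Ext^n_{A_\lambda}(\F_a,e_\lambda W(\mu,b)^\vee)$. The second argument is zero if $\lambda\ne\mu$ and is $\F_b$ if $\lambda=\mu$. This proves (a).

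The projective cover in (b) is $S_\Pi f$, for a primitive idempotent $f$ of degree zero. Removing maximal weights from $\Pi$ one at a time filters it with layers $\bW(\lambda)\otimes_{A_\lambda}\bW(\lambda)^\tau f$. The second factor is a graded summand of a free $A_\lambda$-module, so it is free. Its graded rank is $\hs(\tau(f)W(\lambda))$. This equals $[W(\lambda):V(\mu)]_q$, because the modules $V(\nu)$ are absolutely simple and satisfy $V(\nu)^\vee\cong V(\nu)$.
\end{proof}

\begin{rem}
The Weyl modules of the hyper loop algebra constructed in \cite{JM} are among the $W(\lambda,a)$. Indeed, the spanning set found there involves only nonnegative powers of $t$. So each of them restricts to a quotient of some $W(\lambda,a)$, and the dimensions agree by \cite{BMM} and Theorem \ref{pw}(b).
\end{rem}

\subsection{Hochschild Homology}

Let $N$ be a nonnegatively graded $S_\Pi$-bimodule with finite-dimensional components. By Theorem \ref{pw}(a), $N^*$ is a $C_\Pi$-bicomodule, so it has commuting left and right actions of $\cG$. We make it a $\cG$-module by $m\mapsto hmh^{-1}$. For $N=S_\Pi$ this is the conjugation action on $C_\Pi$.

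\begin{lem}\label{hh}
$H^n(\cG,N^*)\cong\HH_n(S_\Pi,N)^*$.
\end{lem}

\begin{proof}
Multiply a cochain $\varphi(h_1,\dots,h_n)$ on the right by $h_1\cdots h_n$. This identifies the standard complex $N^*\otimes\F[\cG]^{\otimes\bullet}$ with the two-sided complex of the bicomodule $N^*$. The differential of the latter uses only the comultiplication and the two coactions. It is therefore the union of the subcomplexes $N^*\otimes C_{\Pi'}^{\otimes\bullet}$ for $\Pi'\supset\Pi$. By Theorem \ref{pw}(a), these are the graded duals of the Hochschild complexes $N\otimes S_{\Pi'}^{\otimes\bullet}$.

Write $S=S_\Pi$, $S'=S_{\Pi'}$ and $S^{\rm en}=S\otimes S^{\rm op}$. Proposition \ref{epi} gives
\[
N\otimes^L_{(S')^{\rm en}}S'\cong N\otimes^L_{S^{\rm en}}(S\otimes^L_{S'}S)\cong N\otimes^L_{S^{\rm en}}S.
\]
So all inclusions between these subcomplexes are quasi-isomorphisms.
\end{proof}

\begin{prop}\label{bound}
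For the conjugation action on $C_\Pi$,
\[
\sum_{n\ge0}z^n\hs H^n(\cG,C_\Pi)\le\sum_{\lambda\in\Pi}\ \prod_{i\in I}\prod_{r=1}^{\lambda(h_i)}\frac{1+zq^r}{1-q^r}.
\]
\end{prop}

\begin{proof}
Keep the notation of Theorem \ref{pw}. There is an exact sequence of $\cG$-modules
\[
0\to C_{\Pi\setminus\{\lambda\}}\to C_\Pi\to(SeS)^*\to0.
\]
By induction and Lemma \ref{hh}, it suffices to show that $\HH_\bullet(S,SeS)$ has the series indexed by $\lambda$ on the right.

Let $E$ be the span of the polynomial generators of $A_\lambda$. The Koszul complex $A_\lambda\otimes\bigwedge^\bullet E\otimes A_\lambda$ resolves the bimodule $A_\lambda$. By Theorem \ref{pw}(b) and (c), tensoring it with $Se$ and $eS$ gives a resolution $Se\otimes\bigwedge^\bullet E\otimes eS$ of $SeS$ by projective $S$-bimodules. Applying $-\otimes_{S^{\rm en}}S$ gives the complex $eSe\otimes\bigwedge^\bullet E$. Its differential is a sum of commutators with elements of $E$, and these vanish because $eSe=A_\lambda$ is commutative. Hence
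\[
\HH_n(S,SeS)=A_\lambda\otimes{\textstyle\bigwedge^n}E=\Omega^n_{A_\lambda},
\]
which has the required series.
\end{proof}

\section{The Strong Macdonald Theorem}\label{s4}

\subsection{The Group}

Let $\rho_i$ be the representation of $G$ on an admissible lattice $V_i\subset V^0(\omega_i)$, and let $\chi_i$ be its character. Over every field, the $\chi_i$ are coordinates on the affine space $G/\!/G$ \cite{St}. Over $\Z$ we write $G/\!/G=\Spec\Z[\chi_1,\dots,\chi_\ell]$. For $g,h\in\cG$, expand
\[
\tr\rho_i(g)=\sum_{r\ge0}\chi_{i,r}(g)\,t^r,\qquad
\tr\big(\rho_i(g)\rho_i(h)'\rho_i(h)^{-1}\big)=\sum_{r\ge0}\eta_{i,r}(h)(g)\,t^r.
\]
The $\chi_{i,r}$ are invariant functions of degree $r$. The $\eta_{i,r}$ are $1$-cocycles of degree $r+1$, by Lemma \ref{cocycle} applied to the left-trivialized differential $d\chi_i:G\to\g^*$.

\begin{thm}\label{group}
Let $R$ be a commutative ring, with $6\in R^\times$ if $G$ has type $G_2$. Then
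\[
H^\bullet(\cG_R,R[\cG])=R[\chi_{i,r}:i\in I,\ r\ge0]\otimes_R{\textstyle\bigwedge_R}(\eta_{i,r}:i\in I,\ r\ge0).
\]
In other words, $d\chi_{i,r}\mapsto\eta_{i,r}$ defines an isomorphism of algebras
\[
\Omega^\bullet_{J(G/\!/G)/R}\cong H^\bullet(\cG_R,R[\cG]).
\]
\end{thm}

\begin{proof}
Order the generators. By a monomial we mean an ordered cup product of them in which no $\eta_{i,r}$ is repeated. A monomial has type $\lambda\in P^+$ if, for each $i$, exactly $\lambda(h_i)$ of its factors have first index $i$. We begin by proving that the monomials form a basis when $R=\F$.

For linear independence, restrict the functions to $\cT$ and the acting group to $\cT_1$. This gives an algebra homomorphism
\[
H^\bullet(\cG,\F[\cG])\to\F[\cT]\otimes H^\bullet(\cT_1,\F).
\]
For $g\in\cT$ put $a_i(t)=\omega_i(g)=\sum_r a_{i,r}t^r$. Then $\F[\cT]$ is the polynomial ring in the $a_{i,r}$ with the $a_{i,0}$ inverted. Grade the target by $P$, giving $a_{i,r}$ the weight $\omega_i$ and $\theta_{i,r}$ the weight $0$. For any $\mu\in P$, the coefficients of the series $\mu(g)$ then have weight $\mu$.

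The weights of $V_i$ are $\le\omega_i$, and $\omega_i$ occurs once. Up to terms of weight $<\omega_i$, the restriction is therefore
\[
\chi_{i,r}\mapsto a_{i,r},\qquad\eta_{i,r}\mapsto\tilde\theta_{i,r}:=\sum_{s=0}^ra_{i,s}\theta_{i,r-s}.
\]
Since $a_{i,0}$ is invertible, Lemma \ref{torus} shows that the target is the exterior algebra over $\F[\cT]$ on the $\tilde\theta_{i,r}$. Hence the monomials of type $\lambda$ restrict to elements with weights $\le\lambda$ whose components of weight $\lambda$ are linearly independent. Considering a maximal type in a linear relation, we see that all monomials are linearly independent in $H^\bullet(\cG,\F[\cG])$.

Next we count. As functions of $g$, both $\chi_{i,r}$ and $\eta_{i,r}$ are combinations of matrix coefficients of the $\cG$-module $V_i\otimes\F[t]/(t^{r+1})$. So a monomial of type $\lambda\in\Pi$ is a cocycle with values in $C_\Pi$. These cocycles are independent in $H^\bullet(\cG,C_\Pi)$, since they are independent in $H^\bullet(\cG,\F[\cG])$. Put $m_i=\lambda(h_i)$. By the $q$-binomial theorem, the monomials of type $\lambda$ have generating function
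\[
\prod_{i\in I}\ \sum_{j=0}^{m_i}\frac{z^jq^{j(j+1)/2}}{(q)_j\,(q)_{m_i-j}}=\prod_{i\in I}\prod_{r=1}^{m_i}\frac{1+zq^r}{1-q^r}.
\]
This attains the bound of Proposition \ref{bound}. The monomials with type in $\Pi$ are therefore a basis of $H^\bullet(\cG,C_\Pi)$. Taking the direct limit over $\Pi$ proves the claim for $R=\F$.

Now let $M$ be the free $\A$-module on the monomials, viewed as a complex with zero differential. It maps to the standard complex of $\A[\cG]$. The cone $D$ of this map consists of flat $\A$-modules. We have shown that $D\otimes\Q$ is acyclic, and that $D\otimes\F_p$ is acyclic for each prime $p$ not invertible in $\A$. So the cohomology of $D$ is torsion and every prime acts bijectively on it. Hence $D$ is acyclic. Its modules of cycles are torsion free, so $D\otimes_\A R$ is acyclic for every $R$. Thus the monomials are a basis over every $R$.

Finally, the cup product is graded commutative, so $2\eta_{i,r}^2=0$. The cohomology over $\A$ is torsion free. Hence $\eta_{i,r}^2=0$ over $\A$, and therefore over $R$.
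\end{proof}

The proof shows that Proposition \ref{bound} is an equality. Together with Lemma \ref{hh}, this gives the following statement about the hyper current algebra itself.

\begin{cor}
For every saturated $\Pi$, there is an isomorphism of graded vector spaces $\HH_n(S_\Pi)\cong\bigoplus_{\lambda\in\Pi}\Omega^n_{A_\lambda}$.\hfill\qedsymbol
\end{cor}

\subsection{The Lie Algebra}

From now on the characteristic $p$ of $\F$ is zero or very good. The latter means $p\nmid\ell+1$ in type $A_\ell$, $p>2$ in types $B,C,D$, $p>3$ in types $G_2,F_4,E_6,E_7$, and $p>5$ in type $E_8$.

We recall some standard facts, with $\F$ algebraically closed; see \cite{St} for $G$, and \cite[Section 3]{Sl} and \cite[Section 7]{Ja2} for $\g$. The ring $\F[\g]^G$ is polynomial on homogeneous generators $P_1,\dots,P_\ell$ of the same degrees as in characteristic zero. Put $\fc=\Spec\F[\g]^G$. The differentials $dP_j$ are independent at regular nilpotent elements, and the $d\chi_i$ are independent at regular unipotent elements. The general fibers of $\pi:G\to G/\!/G$ and of $\g\to\fc$ are single orbits, whose stabilizers are maximal tori.

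There is also a representation $\rho$ of $G$ whose trace form is nondegenerate on $\g$. Projecting $\rho(g)-1$ orthogonally onto $\g$ gives an equivariant morphism $\phi:G\to\g$ with $\phi(1)=0$ and $d\phi_1={\rm id}$. Let $\bar\phi:G/\!/G\to\fc$ be the induced map. The construction of $\phi$ and part (a) of the next lemma go back to Bardsley and Richardson \cite[Section 9]{BR}. We include a proof.

\begin{lem}\label{slice}
Let $\F$ be algebraically closed. The point $\pi(1)$ has an affine open neighborhood $Y\subset G/\!/G$ with the following properties.
\begin{enumerate}
\item $\bar\phi$ is \'etale on $Y$, and $(\pi,\phi):\pi^{-1}(Y)\to Y\times_\fc\g$ is an isomorphism.
\item On $\pi^{-1}(Y)$ we have $d\chi_i=\sum_jm_{ij}\,(dP_j\circ\phi)$ for some $(m_{ij})\in GL_\ell(\F[Y])$.
\end{enumerate}
\end{lem}

\begin{proof}
Invariant functions separate disjoint closed invariant subsets. So $\phi$ is \'etale on $\pi^{-1}(Y)$ for small $Y$. In particular it is \'etale at a regular unipotent element $u$. The element $\phi(u)$ is nilpotent and its orbit has the same dimension as that of $u$, so it is regular nilpotent. Hence the composite $G\to\g\to\fc$, which equals $\bar\phi\circ\pi$, has surjective differential at $u$. It follows that $\bar\phi$ is \'etale at $\pi(u)=\pi(1)$, and we may assume that it is \'etale on $Y$.

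Now $(\pi,\phi)$ is an \'etale map of smooth varieties. The restriction $\phi:T\to\g^T={\rm Lie}\,T$ is dominant. By the description of the general fibers, $(\pi,\phi)$ is therefore injective on a dense open set. By Zariski's main theorem it is an open immersion. The complement of its image is closed and invariant, and misses the fixed point $(\pi(1),0)$. Since $(Y\times_\fc\g)/\!/G=Y$, shrinking $Y$ removes this complement. This proves (a).

At a general $s\in T$, the vectors $dP_j(\phi(s))$ form a basis of $(\g^*)^T$, and this space contains $d\chi_i(s)$. So the identity in (b) holds with unique invariant rational functions $m_{ij}$ on $G$. Both families of differentials are independent at $u$. Hence $(m_{ij})$ is regular and invertible at $u$. The ring $\F[G]$ is factorial with only constant units, and $G$ has no nontrivial characters. So the numerator and denominator of $m_{ij}$ in lowest terms are invariant. Thus $(m_{ij})$ is a regular invertible matrix near $\pi(1)$.
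\end{proof}

For $x\in J\g$ and $h\in\cG$, expand
\[
P_j(x)=\sum_{r\ge0}P_{j,r}(x)\,t^r,\qquad\langle dP_j(x),h'h^{-1}\rangle=\sum_{r\ge0}\zeta_{j,r}(h)(x)\,t^r.
\]
The $\zeta_{j,r}$ are $1$-cocycles by Lemma \ref{cocycle}.

\begin{thm}\label{lie}
If the characteristic of $\F$ is zero or very good, then
\[
H^\bullet(\cG,\F[J\g])=\F[P_{j,r}:j\in I,\ r\ge0]\otimes{\textstyle\bigwedge}(\zeta_{j,r}:j\in I,\ r\ge0)\cong\Omega^\bullet_{J\fc}.
\]
\end{thm}

\begin{proof}
We may assume that $\F$ is algebraically closed. Put $H=H^\bullet(\cG,\F[J\g])$. Let $M$ be the free $\F[J\fc]$-module on the ordered square-free monomials in the $\zeta_{j,r}$, and let $\Psi:M\to H$ be the natural map. It is linear over $\F[\fc]=\F[P_{1,0},\dots,P_{\ell,0}]$.

Take $Y$ as in Lemma \ref{slice} and put $X=\pi^{-1}(Y)$. Arc spaces commute with \'etale base change, so
\[
Y\times_{G/\!/G}\cG=JX=Y\times_\fc J\g,\qquad Y\times_{G/\!/G}J(G/\!/G)=JY=Y\times_\fc J\fc.
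\]
These identifications are equivariant, with $\cG$ acting trivially on $Y$. Cohomology commutes with flat base change over a ring of invariants. Hence $H\otimes_{\F[\fc]}\F[Y]=H^\bullet(\cG,\F[JX])$. By Theorem \ref{group}, this is the exterior algebra over $\F[JY]$ on the $\eta_{i,r}$.

Lemma \ref{slice}(b) gives the identity of cocycles
\[
\sum_r\eta_{i,r}t^r=\sum_jm_{ij}(t)\sum_r\zeta_{j,r}t^r,\qquad(m_{ij}(t))\in GL_\ell\big(\F[JY][[t]]\big).
\]
So the $\zeta_{j,r}$ are also a basis of the $\F[JY]$-module $H^1(\cG,\F[JX])$. Therefore $\Psi\otimes_{\F[\fc]}\F[Y]$ is bijective.

The map $Y\to\fc$ is flat and its image contains $0$. Hence the kernel and cokernel of $\Psi$ vanish after localization at $0$. They are graded by the polynomial degree on $J\g$, for which the $P_{j,0}$ have positive degree. The annihilator in $\F[\fc]$ of a homogeneous element of either module is then a homogeneous ideal not vanishing at $0$, so it is the unit ideal. Thus $\Psi$ is bijective. In particular $H$ embeds in $H\otimes_{\F[\fc]}\F[Y]$, so $\zeta_{j,r}^2=0$.
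\end{proof}

\begin{rem}
For $\F=\C$ we have $H^\bullet(\cG,-)=H^\bullet(\g[[t]],\g;-)$, and we recover \cite[Theorem B]{FGT}. Some restriction on $p$ is necessary in Theorem \ref{lie}. The part of $t$-degree zero is $H^\bullet(G,\F[\g])$, and Totaro \cite{To} showed that this has higher cohomology whenever $p$ is a torsion prime of $G$. Theorem \ref{group} shows that this defect disappears when $\g$ is replaced by $G$, for instance for $E_8$ in characteristic $2$.
\end{rem}

\subsection{The Critical Level}

Let $\hat\g$ be the central extension of $\g((t))$ at the critical level, with central element $\mathbf 1$. It is defined over $\Z$. Let $\V$ be the vacuum module, induced from the character of $\g[[t]]\oplus\F\mathbf 1$ which is zero on $\g[[t]]$ and sends $\mathbf 1$ to $1$. Here we use the ordinary enveloping algebra, so that $\V$ is the universal affine vertex algebra.

The group $\cG$ acts on $\V$ and preserves the PBW filtration $\V_{\le m}$. The normalized invariant form on $\g$ is nondegenerate in very good characteristic. So the residue pairing identifies
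\[
\gr\V={\rm Sym}\big(\g((t))/\g[[t]]\big)=\F[J\g].
\]
Frenkel and Teleman \cite{FT} proved that in characteristic zero the resulting spectral sequence degenerates at its first term. Equivalently, all the symbol maps
\begin{equation}\label{symbol}
H^n(\cG,\V_{\le m})\longrightarrow H^n(\cG,\gr_m\V)
\end{equation}
are surjective. The case $n=0$ is due to Feigin and Frenkel \cite{FF}.

\begin{thm}\label{crit}
In very good characteristic all the maps \eqref{symbol} are surjective, and hence
\[
\gr H^\bullet(\cG,\V)\cong\Omega^\bullet_{J\fc}.
\]
In particular, the Feigin--Frenkel center $\V^{\cG}$ is a polynomial algebra on vectors whose symbols are the $P_{j,r}$.
\end{thm}

\begin{proof}
We may take $\F=\F_p$. Let $R=\Z_{(p)}$, over which $\V$ and the identification of $\gr\V$ are defined. The reduction of $R[\g]^G$ embeds in $\F_p[\g]^G$, and the two have the same Hilbert series. So the $P_j$ lift to $R[\g]^G$, and the cocycles $P_{j,r}$ and $\zeta_{j,r}$ lift with them. By Theorem \ref{lie}, the map
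\begin{equation}\label{red}
H^\bullet(\cG_R,\gr\V_R)\longrightarrow H^\bullet(\cG_{\F_p},\gr\V_{\F_p})
\end{equation}
is surjective. The long exact sequence for multiplication by $p$ then shows that its source is torsion free.

We prove by induction on $m$ that the maps \eqref{symbol} are surjective over $R$. By the induction hypothesis, $H^{n+1}(\cG_R,\V_{R,\le m-1})$ is an iterated extension of the groups $H^{n+1}(\cG_R,\gr_k\V_R)$ with $k<m$. It is therefore torsion free. The connecting map into it from $H^n(\cG_R,\gr_m\V_R)$ vanishes after tensoring with $\Q$, by \cite{FT}. So this map vanishes, which completes the induction.

Surjectivity of \eqref{symbol} over $\F_p$ now follows from that of \eqref{red}, and Theorem \ref{lie} gives the displayed isomorphism. Finally, $\V^\cG$ is a subalgebra of the center of the vertex algebra $\V$, so it is commutative. Its associated graded algebra is $\F[P_{j,r}]$. Hence any lifts of the $P_{j,r}$ generate it freely.
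\end{proof}

\end{document}
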